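\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\GL}{GL}
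\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Representation growth of the unitriangular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unitriangular group $U_n(q)$ consists of the $n\times n$ unipotent upper triangular matrices over a field with $q$ elements. For every $n$ and $e$, and in every characteristic $p\geq n$, we determine the number of its irreducible characters of degree at most $q^e$ up to a factor bounded in terms of $n$. The answer is an explicit power of $q$, given by a maximum over the compositions of $n$. The proof rests on showing that a character of degree $q^e$ is concentrated on elements whose Springer fibers have dimension at most $e$. As applications, we find the limiting growth exponent of the number of characters of degree $q^{\alpha n^2}$ for $0<\alpha\leq 5/36$, and obtain related results for the Sylow $p$-subgroups of the other Chevalley groups.
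\end{abstract}

\section{Introduction}

A \emph{composition} of $n$ is a sequence $d=(d_1,\dots,d_L)$ of positive integers with sum $n$, or equivalently a partition of $\{1,\dots,n\}$ into intervals. We attach to it the two statistics
\[
a(d):=\sum_j\binom{d_j}{2}\qquad\text{and}\qquad b(d):=\sum_j d_jd_{j+1}.
\]
Let $\FF_q$ be a finite field of characteristic $p$, and let $U_n(q)$ be the group of $n\times n$ unipotent upper triangular matrices over $\FF_q$. A composition cuts such a matrix into blocks. Then $a(d)$ counts the free entries in the diagonal blocks, and $b(d)$ counts the entries in the blocks immediately above them. For $d=(1,2,2,1)$ these are the two positions $\circ$ and the eight positions $*$ in
\[
\left(\begin{array}{c|cc|cc|c}
1&*&*&\cdot&\cdot&\cdot\\ \hline
&1&\circ&*&*&\cdot\\
&&1&*&*&\cdot\\ \hline
&&&1&\circ&*\\
&&&&1&*\\ \hline
&&&&&1
\end{array}\right).
\]

\begin{definition}
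For integers $n\geq1$ and $e\geq0$, let
\[
\nu(n,e):=\max\{\,b(d)-a(d) : d\text{ is a composition of $n$ with }a(d)\leq e\,\}.
\]
For example, when $n=12$ we have
\[
\begin{array}{c|ccccccccccccc}
e&0&1&2&3&4&5&6&7&8&9&10&11&\geq12\\ \hline
\nu(12,e)&11&11&12&13&14&15&15&15&17&17&17&17&18
\end{array}
\]
where the last two jumps come from $(1,2,3,3,2,1)$ and $(1,3,4,3,1)$.
\end{definition}

The irreducible characters of $U_n(q)$ have $q$-power degrees \cite{Isaacs95}, but classifying them is a wild problem. The usual substitutes are Andr\'e's supercharacters \cite{Andre}, which are indexed by labeled set partitions. Marberg \cite{Actions} studies how the linear characters act on these, and counts several families of supercharacters in types A, B, and D. All such counts in type A are polynomials in $q$ of degree less than $n$, and the irreducible characters are far more numerous. In this paper we estimate
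\[
\begin{aligned}
N_{n,e}(q)&:=\text{the number of irreducible characters of $U_n(q)$ of degree $q^e$},\\
R_{n,e}(q)&:=\text{the number of irreducible characters of $U_n(q)$ of degree at most $q^e$}.
\end{aligned}
\]

\begin{theorem}\label{main}
For each $n$ there is a constant $C_n$ such that
\[
q^{\nu(n,e)}\leq R_{n,e}(q)\leq C_n\,q^{\nu(n,e)}
\]
for all $e\geq0$ and all powers $q$ of a prime $p\geq n$.
\end{theorem}

The exponents are irregular for fixed $n$, but they have an explicit limit. Given $0\leq s<1$, define $t\in(0,\pi/3]$ by $2\cos t=1+s$, let $M=\lfloor 2\pi/t\rfloor$, and put
\begin{equation}\label{PE}
P(s):=\frac{1-\cos t}{M-\cot(t/2)\tan(Mt/2)}
\qquad\text{and}\qquad
E(\alpha):=\inf_{0\leq s<1}\bigl(P(s)+s\alpha\bigr).
\end{equation}

\begin{theorem}\label{limit}
Let $0<\alpha\leq 5/36$ and $\epsilon>0$, and let $e_n$ be integers with $e_n/n^2\to\alpha$. For all sufficiently large $n$, we have
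\[
q^{(E(\alpha)-\epsilon)n^2}\leq N_{n,e_n}(q)\leq q^{(E(\alpha)+\epsilon)n^2}
\]
whenever $p\geq n$ and $q$ is sufficiently large in terms of $n$.
\end{theorem}

The concave function $E$ rises from $0$ to $1/12$. Its graph contains infinitely many line segments, one of slope $2\cos(2\pi/k)-1$ for each integer $k\geq6$.

\begin{remark}
The study of $N_{n,e}(q)$ goes back to Lehrer \cite{Lehrer}, who conjectured in 1974 that it is a polynomial in $q$. These numbers have been computed for $n\leq 13$ by Isaacs \cite{Isaacs07} and Evseev \cite{Evseev}, and for $e\leq8$ by Marberg \cite{Enum}. The work closest to ours is that of Lim \cite{Lim}, who finds the leading term of $N_{n,e}(q)$ for the top quarter of the possible values of $e$, and also for $e\leq n/2-1$ when $p\geq n$. He leaves the intermediate degrees open.

For the total number of irreducible characters, Higman \cite{Higman} gave the lower bound $q^{n^2/12+o(n^2)}$, which Vera-L\'opez and Arregi \cite{VLA} made more precise. Soffer \cite{Soffer} proved the upper bound $q^{7n^2/44+o(n^2)}$.
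\end{remark}

The lower bound in Theorem \ref{main} is elementary. For the upper bound, we show that an irreducible character of degree at most $q^e$ has nearly all of its mass on elements whose Springer fibers have dimension at most $e$. Column orthogonality then bounds $R_{n,e}(q)$ by the number of conjugacy classes of such elements. We estimate that number by studying pencils of commuting nilpotent matrices.

Our method gives exponents and not leading coefficients, and it does not cover the primes $p<n$. It also leaves the exponent of $N_{n,e}(q)$ undetermined for $5/36<e/n^2<3/16$, the range between Theorem \ref{limit} and Lim's result on large degrees.

Section \ref{prelim} proves the lower bound and rewrites $b(d)-a(d)$ in terms of Jordan types. Section \ref{supports} relates the degree of a character to its support. After a linear algebra computation in Section \ref{pencils}, we prove Theorem \ref{main} in Section \ref{counting} and Theorem \ref{limit} in Section \ref{curve}. Section \ref{other} treats the other Chevalley groups, including the groups of types B and D considered in \cite{AN,Actions}.

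\section{Compositions and Jordan types}\label{prelim}

We start with the source of all of our lower bounds.

\begin{observation}\label{lower}
Suppose a finite group $U$ has a normal subgroup $H$ of index $q^a$, and $H$ has an abelian quotient of order $q^b$. Then $U$ has at least $q^{b-a}$ irreducible characters of degree at most $q^a$.
\end{observation}

Indeed, the linear characters of $H$ form at least $q^{b-a}$ orbits under $U$. By Clifford's theorem, different orbits induce to characters of degree $q^a$ with no common constituent.

Let $U_d$ be the subgroup of matrices in $U_n(q)$ whose diagonal blocks, for the composition $d$, are identity matrices. It is normal of index $q^{a(d)}$. Reading off the blocks immediately above the diagonal gives a surjective homomorphism $U_d\to\FF_q^{b(d)}$, whose kernel $U_d'$ is also normal in $U_n(q)$. Hence
\begin{equation}\label{lower-eq}
R_{n,e}(q)\geq q^{\nu(n,e)}\qquad\text{for every prime power $q$.}
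\end{equation}

Now let $x$ be a nilpotent $n\times n$ matrix over any field. The numbers $\kappa_i=\dim\ker x^i-\dim\ker x^{i-1}$ form a partition $\kappa(x)$ of $n$, and $m_i=\kappa_i-\kappa_{i+1}$ is the number of Jordan blocks of $x$ of size $i$. Define
\[
a(x):=a(\kappa(x))\qquad\text{and}\qquad
\varphi(x):=n+a(x)-\sum_i m_i^2-\sum_i m_im_{i+1}.
\]
For a unipotent matrix $u$ we write $a(u):=a(u-1)$.

The centralizer $\fz(x)$ of $x$ in $\gl_n$ has dimension $n+2a(x)$. Thus the condition $a(x)>e$ is closed, being defined by minors of $\ad x$. The number $a(x)$ is also the dimension of the \emph{Springer fiber} $\cB_x$, the variety of complete flags preserved by $x$ \cite{Spaltenstein}.

\begin{lemma}\label{rearrange}
For each nilpotent $x$ there is a composition $d$ of $n$ with $a(d)=a(x)$ and $b(d)-a(d)=\varphi(x)$. In particular, $\varphi(x)\leq\nu(n,e)$ whenever $a(x)\leq e$.
\end{lemma}

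\begin{proof}
Take $d=(\dots,\kappa_5,\kappa_3,\kappa_1,\kappa_2,\kappa_4,\dots)$, extended by zeros on both sides. Up to sign, its consecutive differences are $m_1$ and the numbers $m_i+m_{i+1}$ for $i\geq1$. Therefore
\[
n+2a(d)-b(d)=\sum_j d_j^2-\sum_jd_jd_{j+1}=\frac12\sum_j(d_j-d_{j+1})^2=\sum_i m_i^2+\sum_i m_im_{i+1}.\qedhere
\]
\end{proof}

\section{Degrees and supports}\label{supports}

Throughout this section $U=U_n(q)$ and $N=\binom n2$. Our first lemma holds in every characteristic.

\begin{lemma}\label{divisible}
If a character $\chi$ of $U$ vanishes at every $u$ with $a(u)\leq e$, then $q^{e+1}$ divides $\chi(1)$.
\end{lemma}

\begin{remark}
For characters of a finite reductive group there is a familiar link between the $p$-part of the degree and the dimension of a Springer fiber; see \cite{Geck}. The lemma can be derived from Kawanaka's generalized Gelfand--Graev characters \cite{Kawanaka}, as we do in Section \ref{other}. Here we give a direct argument.
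\end{remark}

\begin{proof}
Let $G=\GL_n(q)$. For a partition $\mu$ of $n$, let $P_\mu$ be the parabolic subgroup with unipotent radical $U_\mu$, and set $\gamma_\mu=\Ind_{U_\mu}^G1$ and $\pi_\mu=\Ind_{P_\mu}^G1$.

If $1+x\in U_\mu$ then $\dim\ker x^i\geq\mu_1+\dots+\mu_i$. Thus $\kappa(x)$ dominates $\mu$, and so $a(x)\geq a(\mu)$. Moreover, $U_\mu$ contains an element with $\kappa(x)=\mu$. By triangularity, the characters $\gamma_\mu$ with $a(\mu)>e$ form a basis for the class functions of $G$ supported on the unipotent elements with $a(u)>e$. We may therefore write
\begin{equation}\label{expand}
\Ind_U^G\chi=\sum_{a(\mu)>e}c_\mu\gamma_\mu.
\end{equation}

We claim that each $c_\mu$ is rational with denominator prime to $p$. The inner product $\langle\gamma_\mu,\pi_\lambda\rangle$ is the number of $U_\mu$-orbits on $G/P_\lambda$. The $P_\mu$-orbits on $G/P_\lambda$ correspond to the nonnegative integer matrices with row sums $\mu$ and column sums $\lambda$. Let $M_{\mu\lambda}$ be the number of these matrices. The $U_\mu$-orbits inside one $P_\mu$-orbit are the points of a product of partial flag varieties for $P_\mu/U_\mu=\prod_i\GL_{\mu_i}(q)$, so their number is $1$ modulo $p$. Hence
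\[
\langle\gamma_\mu,\pi_\lambda\rangle\equiv M_{\mu\lambda}\pmod p.
\]
The RSK correspondence gives $M_{\mu\lambda}=\sum_\rho K_{\rho\mu}K_{\rho\lambda}$, where the Kostka matrix $K$ is unitriangular. So the integer matrix $(\langle\gamma_\mu,\pi_\lambda\rangle)$, indexed by all partitions of $n$, has determinant prime to $p$. Since each $\langle\Ind_U^G\chi,\pi_\lambda\rangle$ is an integer, the claim follows.

Evaluating \eqref{expand} at the identity and dividing by $[G:U]$ gives $\chi(1)=\sum_{a(\mu)>e}c_\mu q^{a(\mu)}$, which proves the lemma.
\end{proof}

A character of degree at most $q^e$ is thus nonzero at some element with $a(u)\leq e$. We next show that, for an irreducible character, one such nonzero value forces almost all of the mass onto these elements.

Let $\fu$ be the variety of strictly upper triangular matrices over $\overline{\FF}_q$, let $\mathbf U=1+\fu$, and fix a nontrivial additive character $\theta$ of $\FF_q$. We write $\cL(F)$ for the $\ell$-adic Artin--Schreier sheaf with trace function $\theta\circ F$. We use the following results.
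\begin{enumerate}
\item[(i)] If $p\geq n$ then each irreducible character of $U$ is given by Kirillov's formula
\[
\chi(\exp x)=q^{-k}\sum_{f\in\Omega(\FF_q)}\theta(f(x)),
\]
where $\Omega\subset\fu^*$ is the coadjoint $\mathbf U$-orbit of a rational point and $\dim\Omega=2k$ \cite{Kazhdan}.

\item[(ii)] The Fourier--Deligne transform takes simple perverse sheaves on $\fu^*$ to simple perverse sheaves on $\fu$ \cite[\S1.3]{Laumon}.

\item[(iii)] For a variety $X$ and a regular function $F$ over $\FF_q$, the Frobenius eigenvalues on $H^m_c(X,\cL(F))$ have absolute value at most $q^{m/2}$ \cite{Deligne}.

\item[(iv)] If $X$ is closed in an affine space, then $\sum_m\dim H^m_c(X,\cL(F))$ is bounded in terms of the dimension of that space, the number and degrees of the equations of $X$, and the degree of $F$. The bound does not depend on $q$ \cite{Katz}.
\end{enumerate}

\begin{lemma}\label{mass}
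There is a constant $\beta$, depending only on $n$, with the following property. If $p\geq n$ and $\chi\in\Irr(U)$ is nonzero at some element with $a(u)\leq e$, then
\[
\frac1{|U|}\sum_{a(u)>e}|\chi(u)|^2\leq\frac\beta q.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ and $k$ be as in (i), put $w=N+2k$, and let $\iota:Z\to\fu$ be the inclusion of the closed set $Z=\{x:a(x)>e\}$. Note that $a(\exp x)=a(x)$.

As an orbit of a connected unipotent group, $\Omega$ is closed, smooth, and irreducible. Its constant sheaf, shifted by $2k$, is therefore a simple perverse sheaf on $\fu^*$. By (ii), the complex
\[
\cK=R\pi_!\,\cL(f(x))[w],\qquad\text{where $\pi:\fu\times\Omega\to\fu$ is the projection,}
\]
is a simple perverse sheaf. By the trace formula and our hypothesis, $\cK$ has a nonzero stalk outside $Z$. It follows that $\cK$ has no nonzero quotient supported on $Z$. Now $\iota^*\cK$ lies in perverse degrees $\leq0$, and $\iota_*\,{}^pH^0(\iota^*\cK)$ is such a quotient \cite[\S1.4]{BBD}. Hence $\iota^*\cK$ lies in perverse degrees $\leq-1$. In terms of the sheaves $\cF^j=\iota^*R^j\pi_!\,\cL(f(x))$, this says that
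\[
\dim\operatorname{supp}\cF^j\leq w-j-1.
\]
Applying the same argument to $\overline\chi$ gives the same bound for $\widetilde\cF^j=\iota^*R^j\pi_!\,\cL(-f(x))$.

Consider the groups $H^m=H^m_c\bigl(Z\times\Omega\times\Omega,\ \cL(f(x)-f'(x))\bigr)$. By the K\"unneth formula and the Leray spectral sequence, $H^m$ is built from subquotients of the groups $H^i_c(Z,\cF^j\otimes\widetilde\cF^{j'})$ with $i+j+j'=m$. Such a group vanishes unless $i\leq2(w-1-\max(j,j'))$. Thus $H^m=0$ for $m>2w-2$. The trace formula and (iii) now give
\[
q^{2k}\sum_{x\in Z(\FF_q)}|\chi(\exp x)|^2\leq q^{w-1}\sum_m\dim H^m.
\]

It remains to bound $\sum_m\dim H^m$ in terms of $n$. The orbit map $\mathbf U\to\Omega$ is smooth and its fibers are affine spaces, so pulling back to $Z\times\mathbf U\times\mathbf U$ only shifts the degrees of the groups $H^m$. This variety is defined in $\mathbb A^{3N}$ by minors of $\ad x$, and $f(x)-f'(x)$ pulls back to a polynomial of degree bounded in terms of $n$. So (iv) applies.
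\end{proof}

Define the \emph{commuting variety} $\cC$ and its open subset $\cC_e$ by
\[
\cC:=\{(x,y)\in\fu\times\fu:[x,y]=0\}\qquad\text{and}\qquad\cC_e:=\{(x,y)\in\cC:a(x)\leq e\}.
\]

\begin{proposition}\label{reduction}
If $p\geq n$ and $q\geq2\beta$, then $R_{n,e}(q)\leq 2^{N+1}q^{\dim\cC_e-N}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{divisible} and \ref{mass}, each irreducible character of degree at most $q^e$ satisfies $\sum_{a(u)\leq e}|\chi(u)|^2\geq|U|/2$. Column orthogonality gives
\[
\frac{q^N}{2}R_{n,e}(q)\leq\sum_{a(u)\leq e}\ \sum_{\chi\in\Irr(U)}|\chi(u)|^2=\sum_{a(u)\leq e}|C_U(u)|=|\cC_e(\FF_q)|.
\]
The closure of $\cC_e$ is a union of irreducible components of $\cC$. Since $\cC$ is defined by at most $N$ quadrics, B\'ezout's theorem shows that the degrees of these components sum to at most $2^N$. An affine variety of dimension $D$ and degree $\delta$ has at most $\delta q^D$ points with coordinates in $\FF_q$. Hence $|\cC_e(\FF_q)|\leq2^Nq^{\dim\cC_e}$.
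\end{proof}

\section{A digression on commuting pencils}\label{pencils}

In this section $K$ is an algebraically closed field of characteristic zero or $p\geq n$. Fix a nilpotent $x\in\gl_n(K)$ with conjugacy class $\cO$. We wish to bound the dimension of the closed set
\[
Y_x:=\{y\in\fz(x): x+cy\in\overline\cO\text{ for all }c\in K\}.
\]

Identify $K^n$ with $\bigoplus_k K[T]/(T^k)\otimes W_k$, where $\dim W_k=m_k$ and $x$ acts as multiplication by $T$. Give $T^i\otimes W_k$ the degree $2i+1-k$. This grades $\gl_n$, with $x$ in degree $2$. The module maps $K[T]/(T^l)\to K[T]/(T^k)$ are spanned by the maps $1\mapsto T^j$ with $\max(0,k-l)\leq j<k$, which have degree $2j+l-k$. Thus $\fz(x)=\bigoplus_{j\geq0}\fz_j$, where $\fz_0=\bigoplus_k\End(W_k)$ and $\fz_1=E^+\oplus E^-$ for
\[
E^+=\bigoplus_k\Hom(W_k,W_{k+1})\qquad\text{and}\qquad E^-=\bigoplus_k\Hom(W_{k+1},W_k).
\]
Here $A\in\Hom(W_k,W_{k+1})$ acts by $T^i\otimes v\mapsto T^{i+1}\otimes Av$, and $B\in\Hom(W_{k+1},W_k)$ acts by $T^i\otimes v\mapsto T^i\otimes Bv$. One checks that $A=[x,u_A]$ and $B=[x,u_B]$, where
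\[
u_A(T^i\otimes v)=(k-i)\,T^i\otimes Av\qquad\text{and}\qquad u_B(T^i\otimes v)=-i\,T^{i-1}\otimes Bv.
\]
We may therefore define a bilinear form on $\fz_1$ by
\[
\omega(y,y'):=\tr(uy'),\qquad\text{where }[x,u]=y.
\]
The choice of $u$ does not matter, as $\fz(x)\fz_1$ lies in positive degrees. The form is alternating, since $\tr(u[x,u])=0$, and it is invariant under $\fz_0$. The subspaces $E^+$ and $E^-$ are isotropic, and for $A$ and $B$ as above we have
\[
\omega(A,B)=\binom{k+1}{2}\tr(AB).
\]
If $W_k$ and $W_{k+1}$ are both nonzero then $2k+1\leq n$, so this binomial coefficient is nonzero in $K$. Thus $\omega$ identifies $\fz_1$ with the cotangent bundle of $E^+$. Let
\[
\Lambda:=\{y\in\fz_1:\omega(y,[\xi,y])=0\text{ for all }\xi\in\fz_0\}.
\]

\begin{lemma}\label{conormal}
The set $\Lambda$ is a finite union of conormal bundles, and $\dim\Lambda=\sum_km_km_{k+1}$.
\end{lemma}

\begin{proof}
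We may assume $\fz_1\neq0$, so that $n\geq3$ and $2\neq0$ in $K$. If $y=A+B$ with $A\in E^+$ and $B\in E^-$, then $\omega(y,[\xi,y])=-2\omega([\xi,A],B)$. Hence $y\in\Lambda$ if and only if $B$ annihilates $[\fz_0,A]$, which is the tangent space at $A$ to its orbit under $\prod_k\GL(W_k)$. There are finitely many such orbits, because $E^+$ is a space of representations of a quiver of type A. Each conormal bundle has dimension $\dim E^+$.
\end{proof}

\begin{proposition}\label{pencil}
If $y=\sum_jy_j\in Y_x$ with $y_j\in\fz_j$, then $y_0=0$ and $y_1\in\Lambda$. Consequently
\[
\dim Y_x\leq\dim\fz(x)-\sum_km_k^2-\sum_km_km_{k+1}.
\]
\end{proposition}

\begin{remark}
The vanishing of $y_0$ is essentially a result of McNinch \cite{McNinch}. It can fail in small characteristic, as the regular module of $K[x,y]/(x^p,y^p)$ shows.
\end{remark}

\begin{proof}
The tangent space to $\overline\cO$ at $x$ is $[\gl_n,x]$, which is orthogonal to $\fz(x)$ under the trace form. Since $y$ lies in this tangent space, every $\xi=(\xi^{(k)})\in\fz_0$ satisfies
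\[
0=\tr(\xi y)=\sum_kk\tr\bigl(\xi^{(k)}y_0^{(k)}\bigr).
\]
This forces $y_0=0$, unless $p=n$ and $x$ is a single Jordan block. In that case $y_0$ is a scalar, and it vanishes because $x+y$ is nilpotent.

The variety $\overline\cO$ is stable under scalars and under the torus which defines the grading. Applying both to $x+c\tau y$ shows that $\overline\cO$ contains $x+c(y_1+\tau y_2+\tau^2y_3+\cdots)$ for all $\tau\neq0$. Letting $\tau\to0$, we find that $x+cy_1\in\overline\cO$ for all $c$.

Write $y_1=[x,u]$ with $u$ of degree $-1$, so that $u$ is nilpotent. Then $\overline\cO$ contains the curve
\[
(1+cu)(x+cy_1)(1+cu)^{-1}=x+c^2uy_1(1+cu)^{-1}.
\]
This curve has no linear term in $c$, so its quadratic term $uy_1$ is tangent to $\overline\cO$ at $x$. So is $y_1u=[x,u^2]-uy_1$. For $\xi\in\fz_0$ we conclude that
\[
\omega(y_1,[\xi,y_1])=\tr(\xi y_1u)-\tr(\xi uy_1)=0.
\]
Thus $y_1\in\Lambda$. The dimension bound follows from Lemma \ref{conormal}, since $\dim\fz_0=\sum_k m_k^2$ and $\dim\fz_1=2\sum_k m_km_{k+1}$.
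\end{proof}

\section{Counting characters of bounded degree}\label{counting}

The next result is the last ingredient of Theorem \ref{main}. Its proof uses the fact that the components of a commuting variety are stable under linear changes of the pair $(x,y)$. We take this device from Premet \cite{Premet}; Goodwin and R\"ohrle apply it to $\cC$ in \cite{GR}.

\begin{proposition}\label{dimension}
In characteristic zero or $p\geq n$, we have $\dim\cC_e\leq N+\max\{\varphi(x):a(x)\leq e\}$.
\end{proposition}

\begin{proof}
Let $X$ be an irreducible component of $\cC$ which meets $\cC_e$. There is a nilpotent conjugacy class $\cO$ such that $X^\circ=\{(x,y)\in X:x\in\cO\}$ is dense in $X$. Since $\cC_e$ is open, $a(x)\leq e$ for $x\in\cO$.

The additive group acts on $\cC$ by $(x,y)\mapsto(x+cy,y)$. Being connected, it preserves $X$. Every point of $X$ has its first coordinate in $\overline\cO$, so $y\in Y_x$ for all $(x,y)\in X^\circ$.

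Let $\mathbf G=\GL_n$ and let $\mathbf B$ be its upper triangular subgroup. Consider the map
\[
\mathbf G\times X^\circ\to\gl_n\times\gl_n\times\mathbf G/\mathbf B,\qquad(g,x,y)\mapsto(gxg^{-1},\,gyg^{-1},\,g\mathbf B).
\]
Its fibers have dimension at most $\dim\mathbf B=N+n$. Its image consists of triples $(x,y,F)$ with $x\in\cO$, $y\in Y_x$, and $F\in\cB_x$. Therefore
\[
\dim\mathbf G+\dim X\leq N+n+\dim\cO+\dim Y_x+a(x).
\]
As $\dim\cO=\dim\mathbf G-\dim\fz(x)$, Proposition \ref{pencil} gives $\dim X\leq N+\varphi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is \eqref{lower-eq}. If $q\geq2\beta$, then Propositions \ref{reduction} and \ref{dimension} and Lemma \ref{rearrange} give $R_{n,e}(q)\leq2^{N+1}q^{\nu(n,e)}$. If $q<2\beta$, then $R_{n,e}(q)\leq|U_n(q)|\leq(2\beta)^N$.
\end{proof}

We record two immediate consequences. The symbol $\asymp$ indicates equality up to factors bounded in terms of $n$.

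\begin{corollary}
As $q\to\infty$ through powers of primes $p\geq n$, the following hold:
\begin{enumerate}
\item[(1)] If $\nu(n,e)>\nu(n,e-1)$ then $N_{n,e}(q)\asymp q^{\nu(n,e)}$.
\item[(2)] For each real $s\geq0$, we have
\[
\sum_{\chi\in\Irr(U_n(q))}\chi(1)^{-s}\asymp \max_d\, q^{\,b(d)-(1+s)a(d)},
\]
where $d$ ranges over the compositions of $n$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{main} also has a meaning over $\CC$. Let $X_k\subset\fu^*$ be the set of $f$ for which the form $f([\cdot,\cdot])$ has rank $2k$. This is the union of the coadjoint orbits of dimension $2k$. It is defined over $\ZZ$ and has $q^{2k}N_{n,k}(q)$ points over $\FF_q$ when $p\geq n$. The Lang--Weil estimates give $\max_{k\leq e}(\dim X_k-2k)=\nu(n,e)$ in characteristic zero. In other words, the complex coadjoint orbits of dimension at most $2e$ depend on exactly $\nu(n,e)$ parameters.
\end{remark}

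\section{The limit curve}\label{curve}

To prove Theorem \ref{limit} we solve the continuous version of the problem defining $\nu(n,e)$. With $s$, $t$, and $M$ as in \eqref{PE}, define
\[
Q_s(\delta):=\sum_j\delta_j\delta_{j+1}-\cos t\sum_j\delta_j^2
\]
for any finite real sequence $\delta$. Call $\delta$ a \emph{distribution} if its entries are nonnegative with sum $1$.

\begin{lemma}\label{optimum}
The following properties hold:
\begin{enumerate}
\item[(1)] The maximum of $Q_s$ over all distributions is $P(s)$, and a palindromic distribution attains it.
\item[(2)] For each $0<\alpha\leq5/36$ there are $s\in[0,1)$ and a distribution $\delta$ with $Q_s(\delta)=P(s)$ and $\frac12\sum_j\delta_j^2=\alpha$. These satisfy $\sum_j\delta_j\delta_{j+1}-\alpha=P(s)+s\alpha=E(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\RR^L$ the form $Q_s$ has eigenvectors $\bigl(\sin\frac{ij\pi}{L+1}\bigr)_{j=1}^L$ with eigenvalues $\cos\frac{i\pi}{L+1}-\cos t$, for $1\leq i\leq L$.

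First take $L=M-1$, and define
\begin{equation}\label{maximizer}
\delta^*_j=\frac{\cos\bigl((j-M/2)t\bigr)-\cos(Mt/2)}{\sin(Mt/2)\cot(t/2)-M\cos(Mt/2)}\qquad\text{for }0\leq j\leq M.
\end{equation}
Then $\delta_0^*=\delta_M^*=0$. The remaining entries are positive, since $5\pi/6\leq Mt/2\leq\pi$, and they form a palindromic sequence with sum $1$. For $1\leq j\leq M-1$ we have
\[
\delta^*_{j-1}+\delta^*_{j+1}-2\delta^*_j\cos t=2P(s).
\]
Hence $Q_s(\delta^*)=P(s)>0$, and $\delta^*$ is $Q_s$-orthogonal to every vector with sum zero. Since $t\leq2\pi/M$, the form has only one positive eigenvalue on $\RR^{M-1}$, so it is negative semidefinite on the vectors with sum zero. Thus $Q_s$ is concave on the distributions in $\RR^{M-1}$, with maximum $P(s)$.

Now let $L\geq M$, and let $\delta$ maximize $Q_s$ among the distributions in $\RR^L$. The eigenvector with $i=2$ has sum zero and positive eigenvalue, so $\delta$ cannot be an interior point of the simplex. Deleting a zero entry of $\delta$ does not decrease $Q_s$. Part (1) follows by induction on $L$.

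For fixed $M$, the distribution \eqref{maximizer} depends continuously on $t\in[\frac{2\pi}{M+1},\frac{2\pi}{M}]$. At $t=2\pi/k$ with $k\geq6$, the choices $M=k$ and $M=k-1$ both give distributions on which $Q_s$ takes the value $(1-\cos t)/k=P(s)$. We may regard both as lying in $\RR^{k-1}$, and by concavity the segment between them consists of maximizers. The values of $\frac12\sum_j\delta_j^2$ at its two ends are
\begin{equation}\label{ends}
\frac{3}{4k}\qquad\text{and}\qquad\frac{3+\tan^2(\pi/k)}{4k}.
\end{equation}
These arcs and segments join to form a continuous path of pairs $(s,\delta)$ with $Q_s(\delta)=P(s)$. Along this path $\frac12\sum_j\delta_j^2$ starts at $5/36$, where $s=0$ and $\delta=\frac16(1,2,2,1)$, and takes arbitrarily small values. It therefore takes every value in $(0,5/36]$.

Finally, for such a pair and any $s'\in[0,1)$ we have
\[
\sum_j\delta_j\delta_{j+1}-\alpha=Q_{s'}(\delta)+s'\alpha\leq P(s')+s'\alpha,
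\]
with equality when $s'=s$.
\end{proof}

Every composition $d$ of $n$ satisfies $b(d)-(1+s)a(d)=Q_s(d)+(1+s)n/2$. Part (1) therefore gives
\begin{equation}\label{nu-bound}
\nu(n,e)\leq P(s)n^2+se+(1+s)n/2\qquad\text{for all }0\leq s<1.
\end{equation}

\begin{remarks}
Two features of this computation are worth isolating.
\begin{enumerate}
\item[(i)] Between the two numbers \eqref{ends}, we have
\[
E(\alpha)=\frac{1-\cos(2\pi/k)}{k}+\bigl(2\cos(2\pi/k)-1\bigr)\alpha.
\]
These are the line segments mentioned in the introduction. In particular, $E(\alpha)=1/12$ for $1/8\leq\alpha\leq5/36$.

\item[(ii)] Taking $s=0$ in \eqref{nu-bound} gives $\nu(n,e)\leq\lfloor n(n+6)/12\rfloor$. It is known that $U_n(q)$ has at least $(q-1)^{\lfloor n(n+6)/12\rfloor}$ irreducible characters \cite{VLA,Lim}. So the extreme case $e=N$ of Theorem \ref{main} gives, for $p\geq n$, the exponent predicted in \cite[Conjecture 1.5]{Lim}.
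\end{enumerate}
\end{remarks}

To pass from $R_{n,e}(q)$ to $N_{n,e}(q)$, we need two standard ways of adjusting the degree of a character.

\begin{observation}\label{adjust}
For $m,l\geq1$ and $k\geq0$, the following inequalities hold:
\begin{enumerate}
\item[(1)] $N_{m+2,\,k+m}(q)\geq N_{m,k}(q)$.
\item[(2)] $N_{m+l,\,k+j}(q)\geq N_{m,k}(q)$ whenever $0\leq j\leq\lfloor(l-1)^2/4\rfloor$.
\end{enumerate}
\end{observation}

\begin{proof}
The first row and last column of $U_{m+2}(q)$ form a normal Heisenberg subgroup with quotient $U_m(q)$. A supercharacter indexed by the single arc $(1,m+2)$ has degree $q^m$ and a nontrivial central character, so it restricts irreducibly to this subgroup. By Gallagher's theorem, its products with the irreducible characters of the quotient are irreducible and distinct. This gives (1).

For (2), note that $U_m(q)\times U_l(q)$ is a quotient of $U_{m+l}(q)$, and that $U_l(q)$ has an irreducible character of degree $q^j$ for each $j$ in the stated range \cite{Huppert}.
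\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Choose $s$ and $\delta$ as in Lemma \ref{optimum}(2). The upper bound follows from Theorem \ref{main} and \eqref{nu-bound}.

For the lower bound, fix $0<\eta\leq1/10$. Let $d$ be the composition with parts $\lfloor(1-\eta)n\delta_j\rfloor$, omitting zeros, and write $n'$ for its sum. Put $a=a(d)$ and $b=b(d)$. Then $n'=(1-\eta)n+O(1)$, and
\[
a=(1-\eta)^2\alpha n^2+O(n),\qquad b-a=(1-\eta)^2E(\alpha)n^2+O(n).
\]
The group $U_{n'}(q)/U_d'$ has order $q^{a+b}$ and an abelian subgroup of index $q^a$. Its irreducible characters have degree at most $q^a$, and the squares of their degrees sum to $q^{a+b}$. Hence for some $k\leq a$ we have
\begin{equation}\label{many}
N_{n',k}(q)\geq\frac{q^{a+b-2k}}{a+1}\geq\frac{q^{b-a}}{a+1}.
\end{equation}
When $q$ is large in terms of $n$, Theorem \ref{main} and \eqref{nu-bound} force
\[
a+b-2k\leq\nu(n',a)\leq b-a+O(n).
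\]
Thus $k=a-O(n)$, and so $0\leq e_n-k\leq2\alpha\eta n^2$ for large $n$.

Starting from $(m,j)=(n',k)$, replace $(m,j)$ by $(m+2,j+m)$ as long as $e_n-j\geq m$. For large $n$ this takes at most $2\alpha\eta n^2/n'\leq\eta n/3$ steps. It ends with $n-m\geq\eta n/3$ and $0\leq e_n-j<n$. The two parts of Observation \ref{adjust} then give
\[
N_{n,e_n}(q)\geq N_{m,j}(q)\geq N_{n',k}(q).
\]
The theorem follows from \eqref{many} on taking $\eta$ small enough.
\end{proof}

\section{Extensions to other types}\label{other}

Let $\fg$ be a complex simple Lie algebra of rank $r$ with $N$ positive roots. Let $G(q)$ be the group of $\FF_q$-points of the corresponding split adjoint group, and let $U(q)$ be a Sylow $p$-subgroup of $G(q)$.

An $\mathfrak{sl}_2$-triple through a nilpotent element $x\in\fg$ gives a grading $\fg=\bigoplus_j\fg_j$ with $x\in\fg_2$. The centralizer of $x$ is $\fz(x)=\bigoplus_{j\geq0}\fz_j$, where $\dim\fz_j=\dim\fg_j-\dim\fg_{j+2}$. One calls $x$ \emph{even} if $\fg_1=0$. Define
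\[
a(x):=\dim\cB_x=\tfrac12\bigl(\dim\fz(x)-r\bigr)\qquad\text{and}\qquad
\varphi(x):=r+a(x)-\dim\fz_0-\tfrac12\dim\fz_1.
\]
For $\gl_n$, with $r=n$, these formulas agree with our earlier definitions.

\begin{theorem}\label{general}
There are constants $p_0$ and $C$, depending only on $\fg$, such that the following hold for all $p\geq p_0$ and $e\geq0$:
\begin{enumerate}
\item[(1)] The group $U(q)$ has at most $Cq^{\max\{\varphi(x)\,:\,a(x)\leq e\}}$ irreducible characters of degree at most $q^e$.
\item[(2)] If $x$ is even and $a(x)\leq e$, then $U(q)$ has at least $q^{\varphi(x)}$ such characters.
\end{enumerate}
\end{theorem}

\begin{proof}
If $x$ is even then $\dim\fg_0=r+2a(x)$, so $\varphi(x)=\dim\fg_2-a(x)$. Part (2) follows by applying Observation \ref{lower} to the unipotent radical of the parabolic subgroup defined by the grading.

For (1) we follow the proof of Theorem \ref{main}. When $p$ is large, the exponential map identifies the nilpotent and unipotent varieties equivariantly. We use it to define $a(u)$ for unipotent $u$.

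We first establish Lemma \ref{divisible} for $U(q)$. Each unipotent class of $G(q)$ has a generalized Gelfand--Graev character $\Gamma_u$. This character has degree $[G(q):U(q)]\,q^{a(u)}$ and vanishes outside the closure of the geometric class of $u$ \cite{Kawanaka}. For large $p$, Geck and H\'ezard \cite[Theorem 4.5]{GH} prove that the $\Gamma_u$ form a $\ZZ$-basis of the unipotently supported virtual characters of $G(q)$. The $\Gamma_u$ with $a(u)>e$ are supported on the closed set of unipotent elements with $a>e$, and by counting they span the class functions supported there. So if $\chi$ vanishes wherever $a(u)\leq e$, then $\Ind_{U(q)}^{G(q)}\chi$ is an integer combination of these $\Gamma_u$. Comparing degrees shows that $q^{e+1}$ divides $\chi(1)$.

Kirillov's formula holds for $U(q)$ when $p$ is large \cite{Kazhdan}. The proofs of Lemma \ref{mass} and Proposition \ref{reduction} therefore apply as written, with $\fu$ the nilradical of a Borel subalgebra.

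It remains to show that $\dim\cC_e\leq N+\max\{\varphi(x):a(x)\leq e\}$. The variety $\cC_e$ is defined over $\ZZ$, so its dimension in large characteristic equals its dimension over $\CC$. By the proof of Proposition \ref{dimension}, it is enough to show over $\CC$ that
\begin{equation}\label{general-pencil}
\dim Y_x\leq\dim\fz(x)-\dim\fz_0-\tfrac12\dim\fz_1,
\end{equation}
where $Y_x\subset\fg$ is defined using the adjoint orbit of $x$.

Embed $\fg$ in $\gl(\fg)$ by the adjoint representation. For a suitable Jordan basis, the grading of Section \ref{pencils} extends that of $\fg$. Proposition \ref{pencil} shows that each $y\in Y_x$ has $y_0=0$ and $y_1\in\Lambda\cap\fg$. The variety $\Lambda$ is isotropic for $\omega$ by Lemma \ref{conormal}, and any subvariety of an isotropic variety is isotropic \cite[Proposition 1.3.30]{CG}.

On the other hand, $\omega$ is nondegenerate on the subspace $\fz_1\subset\fg$. Indeed, the Killing form is nondegenerate on the sum of the two-dimensional irreducible $\mathfrak{sl}_2$-submodules of $\fg$, and there it pairs the weight spaces of weights $1$ and $-1$. Hence $\dim(\Lambda\cap\fg)\leq\frac12\dim\fz_1$, which proves \eqref{general-pencil}.
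\end{proof}

The two bounds agree whenever the maximum is attained at an even element. We do not know whether the upper bound is sharp in general. In the classical types it is sharp enough to give the growth of the representation zeta function.

\begin{corollary}
Fix $0\leq s<1$. If $\fg$ has type $B_n$, $C_n$, or $D_n$ and $p$ is sufficiently large in terms of $n$, then
\[
\log_q\sum_{\chi\in\Irr(U(q))}\chi(1)^{-s}=2P(s)n^2+O(n),
\]
where the implied constant depends only on $s$.
\end{corollary}

\begin{proof}
Write $g_j=\dim\fg_j$. Since $\dim\fz(x)=g_0+g_1$, we have
\[
\varphi(x)-s\,a(x)=\frac{1+s}{2}(r-g_0)-\frac s2g_1+g_2+\frac12g_3.
\]
Let $V$ be the natural module, of dimension $2n$ or $2n+1$. As $\fg$ is the exterior or symmetric square of $V\cong V^*$, each $g_j$ equals $\frac12\dim\gl(V)_j+O(n)$. So $\varphi(x)-s\,a(x)$ is within $O(n)$ of half of the same quantity computed in $\gl(V)$. By Lemma \ref{rearrange} and \eqref{nu-bound}, the latter is at most $4P(s)n^2+O(n)$. Theorem \ref{general}(1) now gives the upper bound.

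For the lower bound, take a palindromic maximizer $\delta\in\RR^{M-1}$ from Lemma \ref{optimum}(1). Choose a palindromic sequence of nonnegative integers $d_j=2n\delta_j+O(1)$ with sum $2n$. Let $h$ be the dominant real coweight which takes the value $j-M/2$ on exactly $d_j$ of the $2n$ nonzero weights of $V$.

The root subgroups of the roots $\gamma$ with $\gamma(h)\geq1$ generate a normal subgroup of $U(q)$, which is abelian modulo the root subgroups with $\gamma(h)\geq2$. There are $\frac14\sum_jd_j^2+O(n)$ positive roots with $\gamma(h)<1$, and $\frac12\sum_jd_jd_{j+1}+O(n)$ roots with $1\leq\gamma(h)<2$. By Observation \ref{lower},
\[
\log_q\sum_{\chi}\chi(1)^{-s}\geq\tfrac12Q_s(d)-O(n)=2P(s)n^2-O(n).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} C. A. M. Andr\'e, Basic characters of the unitriangular group, \emph{J. Algebra} \textbf{175} (1995), 287--319.

\bibitem{AN} C. A. M. Andr\'e and A. M. Neto, Super-characters of finite unipotent groups of types $B_n$, $C_n$ and $D_n$, \emph{J. Algebra} \textbf{305} (2006), 394--429.

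\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} \textbf{100} (1982), 5--171.

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{Deligne} P. Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} \textbf{52} (1980), 137--252.

\bibitem{Evseev} A. Evseev, Reduction for characters of finite algebra groups, \emph{J. Algebra} \textbf{325} (2011), 321--351.

\bibitem{Geck} M. Geck, On the $p$-defect of character degrees of finite groups of Lie type, arXiv:math/0405554.

\bibitem{GH} M. Geck and D. H\'ezard, On the unipotent support of character sheaves, \emph{Osaka J. Math.} \textbf{45} (2008), 819--831.

\bibitem{GR} S. M. Goodwin and G. R\"ohrle, On commuting varieties of nilradicals of Borel subalgebras of reductive Lie algebras, arXiv:1209.1289.

\bibitem{Higman} G. Higman, Enumerating $p$-groups I: Inequalities, \emph{Proc. London Math. Soc.} \textbf{10} (1960), 24--30.

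\bibitem{Huppert} B. Huppert, A remark on the character-degrees of some $p$-groups, \emph{Arch. Math.} \textbf{59} (1992), 313--318.

\bibitem{Isaacs95} I. M. Isaacs, Characters of groups associated with finite algebras, \emph{J. Algebra} \textbf{177} (1995), 708--730.

\bibitem{Isaacs07} I. M. Isaacs, Counting characters of upper triangular groups, \emph{J. Algebra} \textbf{315} (2007), 698--719.

\bibitem{Katz} N. M. Katz, Sums of Betti numbers in arbitrary characteristic, \emph{Finite Fields Appl.} \textbf{7} (2001), 29--44.

\bibitem{Kawanaka} N. Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, \emph{Adv. Stud. Pure Math.} \textbf{6} (1985), 175--206.

\bibitem{Kazhdan} D. Kazhdan, Proof of Springer's hypothesis, \emph{Israel J. Math.} \textbf{28} (1977), 272--286.

\bibitem{Laumon} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} \textbf{65} (1987), 131--210.

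\bibitem{Lehrer} G. I. Lehrer, Discrete series and the unipotent subgroup, \emph{Compositio Math.} \textbf{28} (1974), 9--19.

\bibitem{Lim} M. Y. Lim, On asymptotics of unitriangular groups, arXiv:2612.35750.

\bibitem{Actions} E. Marberg, Actions and identities on set partitions, \emph{Electron. J. Combin.} \textbf{19} (2012).

\bibitem{Enum} E. Marberg, Combinatorial methods of character enumeration for the unitriangular group, \emph{J. Algebra} \textbf{345} (2011), 295--323.

\bibitem{McNinch} G. J. McNinch, On the centralizer of the sum of commuting nilpotent elements, \emph{J. Pure Appl. Algebra} \textbf{206} (2006), 123--140.

\bibitem{Premet} A. Premet, Nilpotent commuting varieties of reductive Lie algebras, \emph{Invent. Math.} \textbf{154} (2003), 653--683.

\bibitem{Soffer} A. Soffer, Upper bounds on the number of conjugacy classes in unitriangular groups, arXiv:1411.5389.

\bibitem{Spaltenstein} N. Spaltenstein, The fixed point set of a unipotent transformation on the flag manifold, \emph{Indag. Math.} \textbf{38} (1976), 452--456.

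\bibitem{VLA} A. Vera-L\'opez and J. M. Arregi, Conjugacy classes in unitriangular matrices, \emph{Linear Algebra Appl.} \textbf{370} (2003), 85--124.

\end{thebibliography}
\end{document}
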